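# Stable limits of $\mathbb Z/5$-Godeaux surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the stable limit of every one-parameter family of Godeaux surfaces with fundamental group $\mathbb Z/5$. We classify the irreducible limits and show that the normalised KSBA compactification has exactly fourteen boundary divisors.

## 1. Introduction

The quotient $X=Y/G$ of a smooth quintic $Y\subset\mathbb P^3$ by a free action of $G=\mathbb Z/5$ has $K_X^2=1$ and $p_g=q=0$. These are Godeaux's original surfaces, and they are dense in an $8$-dimensional component of the Gieseker moduli space [Miy, Rei78]. Let $\overline{\mathfrak G}$ be the normalisation of the closure of this component in the moduli space of stable surfaces [KSB, Kol23]. Its *boundary* is the locus of surfaces whose singularities are worse than canonical.

The Gorenstein surfaces in the boundary are covered by the classification of Franciosi, Pardini and Rollenske [FPR]; see also [FR, FFP]. Kazanova [Kaz] showed that no limit has a point $\frac14(1,1)$ as its only singularity. For other torsion groups some boundary divisors are constructed in [Kaz, CU, DRU]. Complete descriptions exist for certain abelian covers of rational surfaces [AP] but, as far as we know, for no component of Godeaux surfaces.

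Here we give an explicit stable reduction for all families in $\overline{\mathfrak G}$ and use it to find all boundary divisors. There are fourteen, listed in Table 1. We also show that every irreducible limit is the quotient of a quintic or of a surface of degree $10$ in $\mathbb P(1,1,2,4)$. The main statements are collected in Section 7.

**Table 1.** The boundary divisors. The general member is $X_0=Y_0/G$. In the reducible cases the third column describes one component of $Y_0$.

| case | $X_0$ | $Y_0$ | section |
|---|---|---|---|
| $(W_5)$ | one point $\frac1{25}(1,9)$ | quintic through a fixed point | 5 |
| $(W_{10})$ | one point $\frac1{100}(1,29)$ | $Y_{10}\subset\mathbb P(1,1,2,4)$ | 5 |
| $(T_1)$ | two components | $Y_{10}\subset\mathbb P(1,2,3,4)$ | 6.3 |
| $(T_2)$ | two components | $Y_{20}\subset\mathbb P(1,4,6,7)$ | 6.3 |
| $(T_3)$ | two components | $Y_{15}\subset\mathbb P(1,3,4,6)$ | 6.3 |
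| $(V_1)$ | two components | $Y_{20}\subset\mathbb P(1,2,6,9)$ | 6.3 |
| $(V_3)$ | two components | $Y_{25}\subset\mathbb P(1,3,7,11)$ | 6.3 |
| $(V_4)$ | two components | $Y_{40}\subset\mathbb P(1,4,11,18)$ | 6.3 |
| $(T_4),(V_2)$ | two components | toric hypersurface | 6.3 |
| $(IV),(III),(I_2),(I_1)$ | reducible | birationally, a degree $5$ base change of a rational elliptic surface with a fibre of that type | 6.2 |

We study the limit of the pair $(\mathbb P^3,Y)$. The condition $p_g(X)=0$ forbids isolated non-log-canonical points on its local models. As a result, stable reduction fails to be toric only along a quadric cone and a twisted cubic.

We borrow the weight function of [MN], and our use of polytopes is in the spirit of [Bat]. Degenerations of quintics to double quadrics and of $\mathbb P^3$ to $\mathbb P(1,1,2,4)$ appear in [Ran, DeV]. Boundary divisors with a weighted hypersurface component were found for other surfaces in [GPSZ].

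## 2. Stable limits and valuations

### 2.1. Set-up

Let $G$ act on $y_0,y_1,y_2,y_3$ with weights $1,2,4,3$, and take indices modulo $4$. The fixed points are the coordinate points. The invariant quintics are spanned by
$$A_i=y_i^5,\qquad B_i=y_i^3y_{i+2}y_{i+3},\qquad C_i=y_iy_{i+2}^2y_{i+3}^2 .$$
We consider them up to rescaling the variables and up to the rotation $\sigma\colon y_i\mapsto y_{i+1}$.

Let $k\supset\mathbb C$ be algebraically closed and let $K=\overline{k(t)}$, with an extension of the $t$-adic valuation. Fix a smooth invariant quintic $Y=\{F=0\}$ over $K$. Models are taken after a sufficiently large finite base change.

From [Kol13, Kol23] we use the following facts:

- stable limits of pairs exist and are unique;
- inversion of adjunction holds;
- plurigenera are constant in stable families;
- the normalisation of a stable pair, with its conductor, admits only finitely many glueings.

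If $Y_0$ is the stable limit of $Y$, then that of $X$ is $X_0=Y_0/G$. By purity, $Y_0\to X_0$ is étale over the smooth locus, so $X_0$ determines $(Y_0,G)$ up to finitely many choices. By Zariski's main theorem, $(Y_0,G)$ depends only on the point of $\overline{\mathfrak G}$. The *number of moduli* of $Y_0$ is the least transcendence degree of a field of definition. It equals the dimension of the closure of this point.

### 2.2. The dual graph

Put $S=K[y_0,\dots,y_3]$ and $\Omega=dy_0\wedge\dots\wedge dy_3$. A *valuation* is a graded divisorial valuation $w$ of $S$ extending that of $K$. We write $|g|=\exp(-w(g))$.

Let $w(\Omega)$ be the weight of $\Omega$ [MN]. Our convention is that a generator of the relative canonical sheaf of a smooth model $\mathcal U$ has as weight the log discrepancy of $w$ for $(\mathcal U,\mathcal U_0)$. Set $\phi(w)=w(\Omega)-w(F)$, and call $w$ *normalised* if $\phi(w)=0$. The valuation $w+\phi(w)\deg$ is always normalised.

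Let $(\mathcal P,\mathcal Y)$ be the stable model of $(\mathbb P^3,Y)$. By adjunction, $\mathcal Y$ is the stable model of $Y$. Identifying $g\in S_n$ with $g\,(\Omega/F)^n$, we have
$$\mathcal R_n:=H^0(\mathcal P,n(K_{\mathcal P}+\mathcal Y))=\{g\in S_n : w(g)\ge0\text{ for all normalised }w\}.\tag{1}$$
It suffices to test the valuations of the components of $\mathcal P_0$.

Along a divisor shared by two components, $\mathcal P$ has the form $xx'=t^a$. The monomial valuations in $x,x'$ form an edge joining the two components. Let $\Gamma$ be the resulting graph of normalised valuations; we work with its rational points. It is connected because $\mathcal P_0$ is connected and $S_2$.

A *chart* is a model $\mathcal U=\mathbb G_m^a\times\mathbb A^{4-a}$ of an open cone in $\mathbb A^4_K$, with homogeneous $G$-semi-invariant coordinates. Its *valuation* is that of $\mathcal U_0$. A bar denotes the initial form on $\mathcal U_0$, and a term of $F$ is *active* if it contributes to $\bar F$.

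**Lemma 2.1.** *Let $v$ be the valuation of a chart, and let $w\in\Gamma$ have a centre on $\mathcal U_0$. If $\{\bar F=0\}$ is slc or empty at the generic point of this centre, then $w=v$.*

*Proof.* We have $v\le w$ on $S$, and $\phi(v)\le\phi(w)=0$ by inversion of adjunction. By (1), $0\le v+\phi(v)\deg\le w$ on $\mathcal R$. Since $w$ vanishes on some element of positive degree, $v$ is normalised and is a log canonical place of $(\mathcal P,\mathcal Y+\mathcal P_0)$. Its centre contains that of $w$. Thus $v=w$, or both lie on one closed edge, where $v\le w$ forces equality. ∎

**Lemma 2.2.** *Let $w\in\Gamma$ be the valuation of a chart, and let $\mathbb T\cong\mathbb G_m^4$ be an open cone in $\mathcal U_0$. Write $\bar\Omega$ as a monomial $\mu$ times the invariant volume form of $\mathbb T$. Let $N$ be the Newton polytope of $\bar F/\mu$.*

1. *If $g\in\mathcal R_n$ and $w(g)=0$, the exponents of $\bar g$ lie in $nN$. Hence $\dim N\ge2$, and $\dim N=3$ if $w$ is a component. In particular $\bar F$ is never a binomial.*
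2. *If $w$ is a component, its normalisation $(W,\Delta)$ is defined over every algebraically closed field containing the coefficients of $\bar F$.*

*Proof.* For (1), apply formula (1) to the normalisations of the valuations close to $w$ that are monomial in lifts of the coordinates of $\mathbb T$. The forms $\bar g$ generate the homogeneous coordinate ring of the centre of $w$, which gives the bounds on $\dim N$.

For (2), choose a simple normal crossing compactification $(\bar U,B)$ of $U=(\mathbb T\setminus\{\bar F=0\})/\mathbb G_m$ over the given field. The log canonical ring of $(W,\Delta)$ is integral over the forms $\bar g(\bar\Omega/\bar F)^n$, so its elements are regular on $U$. They have at most logarithmic poles, so they lie in $\bigoplus H^0(n(K_{\bar U}+B))$.

This subring is cut out by conditions along the prime divisors of $W$. Since $K_{\bar U}+B$ is Cartier, these conditions are automatic except at log canonical places of $(\bar U,B)$. Such places are toroidal, hence defined over the same field. ∎

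So the moduli of $Y_0$ are bounded by those of the initial forms, taken up to rescaling the coordinates. For instance, components whose initial forms involve only $m$ fixed terms of $F$ together contribute at most $m-4$ moduli.

**Lemma 2.3.** *Take any non-zero invariant quintic over $K$ and a chart in which two of the $y_i$ are units up to scalars. Then the surface $\{\bar F=0\}/\mathbb G_m$ has no isolated non-slc point.*

*Proof.* After a perturbation the quintic is smooth. Since $G$ acts freely, one such point would give five. By inversion of adjunction, after a base change the total space is non-canonical at these points and canonical around them.

Compactify it and take a resolution $\pi$. Let $\mathcal F$ be the sheaf equal to $\omega$ near the five points and to $\pi_*\omega$ elsewhere. By Kollár's theorem [Kol86], $H^1(\pi_*\omega)$ is torsion-free over the base. Hence $H^0(\mathcal F)$, which is free of rank $p_g(Y)=4$, surjects onto $\mathcal F/\pi_*\omega$. This is impossible, since the latter is a sum of five non-zero modules. ∎

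## 3. Stable reduction

From now on *monomial* means monomial in the $y_i$, unless other coordinates are named. We introduce two more kinds of valuations. Each comes with its rotations.

### 3.1. Tents

Suppose a monomial valuation $v$ has $\bar F=y_0\bar q^{\,2}$, with $\bar q\in\langle y_0^2,y_2y_3\rangle$ irreducible. Put $q=y_2y_3-y_0^2$. After completing the square and rescaling, $F$ is a combination of
$$y_0q^2,\quad y_1y_3^2q,\quad y_1^2y_2q,\quad A_0,\ A_1,\ A_2,\ A_3,\ B_1,\ B_2,\ C_1,\ C_2 .$$
We call these the *tent terms*, and keep the names $C_0,B_3,C_3$ for the first three.

Let $v_r$ be the valuation monomial in $y_0,y_1,y_2,q$ that agrees with $v$ on the $y_i$ and has $v_r(q)=v(q)+r$. For $r>0$ its graded ring is the even part of $k[\alpha,\beta,y,z]$, with degrees $1,1,2,4$, where
$$(\bar y_0,\bar y_1,\bar y_2,\bar y_3,\bar q)=(\alpha\beta,\ y,\ \alpha^2,\ \beta^2,\ z).$$
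Take the first $r>0$ for which a term other than $C_0$ is active. As $v$ varies, these valuations form the *tent*. At a point of the tent
$$\bar F=\alpha\beta z^2+zH_6+H_{10},\qquad H_6\in\langle\alpha^2y^2,\beta^4y\rangle,\quad H_{10}\in k[\alpha,\beta,y].\tag{2}$$

**Lemma 3.1.** *The surface (2) is slc on $\{\alpha\beta y\ne0\}$ unless, after rescaling, $\bar F=\alpha\beta z^2+\alpha x^3$ with $x=\beta y-\alpha^3$.*

We call the exceptional points of the tent *cuspidal*.

*Proof.* Suppose the surface is not slc. By Lemma 2.3, the non-zero form $\delta=H_6^2-4\alpha\beta H_{10}$ has factors of multiplicity at least $3$ other than the variables. Their product $J$ is semi-invariant of degree at most $4$.

Since $G$ acts on $\alpha,\beta,y$ with weights $2,4,2$, after rescaling $J$ is $x$, $y^2-\alpha\beta^3$ or $\alpha^2y-\beta^4$. The last two are excluded because $\delta$ contains neither $y^6$ nor $\beta^{12}$. By weights, $\delta$ is then a multiple of $\alpha^2\beta x^3$, and so $H_6=0$. ∎

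### 3.2. Ridges

Put $p=y_0y_1-y_2^2$, $p'=y_1y_3-y_0y_2$ and $\xi=y_1p'-y_2p$. The quadrics $p,p',q$ define a twisted cubic. If the tent has a cuspidal point, we can rescale the variables so that
$$F=y_0q^2+p\xi+2\kappa y_1^2y_2q+a_1y_1^5+a_2y_2^5+b_2y_2^3p+a_0y_0^5+c_1y_0y_3^2p+b_3y_3p'q+a_3y_3^5,\tag{3}$$
with only the first two terms active at that point.

Indeed, these ten forms together with $y_0^3q$ and $y_2p^2$ form a basis with independent initial forms. Rescaling $y_3$ and $y_1$ translates $z$ by multiples of $\alpha^2\beta^2$ and $x$ by multiples of $\alpha^3$. So Hensel's lemma removes the two extra terms.

Set
$$u=y_1/y_2,\quad s=u^5,\quad P=p/y_2^2,\quad Q=u^2q/y_2^2,\quad Z=Q+\kappa s.$$
Then $y_2,u,P,Z$ are coordinates on $\{y_1y_2\neq0\}$. With $\eta=1+P$ and $\theta=\eta^2+Q$, the function $f=sF/y_2^5$ equals
$$\eta Q^2+s(P^3+PQ+2\kappa Q+b_2P+a_2)+a_1s^2+a_0\eta^5+c_1\eta\theta^2P+b_3\theta(Q+\eta P)Q+a_3\theta^5/s .$$
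Put $e=\kappa(\kappa-1)$, $\hat a_1=a_1-\kappa^2+\kappa^2b_3$ and $\hat b_2=b_2-\kappa b_3$. Define
$$f_0=Z^2+sP^3+(b_3+(1-2\kappa)s)PZ+(c_1+\hat b_2s+es^2)P+a_3/s+a_0+a_2s+\hat a_1s^2,$$
$$\rho_0^6=\max\left\{|s|^3,\ |es|^{3/2},\ |\hat a_1s|,\ |a_2|,\ |\hat b_2|^{3/2},\ |a_0/s|,\ |c_1/s|^{3/2},\ |a_3/s^2|,\ |b_3^2/s|^3\right\}.\tag{4}$$
Let $w_{s,\rho}$ be the normalised valuation, monomial in $y_2,u,P,Z$, with given $|s|$ and with $|P|=\rho^2$ and $|Z|=|s|^{1/2}\rho^3$. The cuspidal points are the $w_{s,1}$ with $|s|$ in the bounded open interval where $\rho_0<1$.

The *ridge* is the path $w_{s,\rho_0}$ over this interval. Its *front end* is the one with larger $|s|$, and the other is its *back end*. The *slope* of an entry of (4) is its exponent of $|s|$. The slope of the dominant entry decreases from front to back.

**Lemma 3.2.** *For $\rho_0<\rho<1$, the initial form of $f$ at $w_{s,\rho}$ is $Z^2+sP^3$. On the ridge it is that of $f_0$, to which one adds $-b_3s(3P^2-3sP+s^2+2Z)$ if $|\kappa-1|<1$ and $|b_3|=|s|=\rho^2$. On the ridge it defines an slc surface in $\{u\ne0\}$.*

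*Proof.* Let $\rho_0\le\rho<1$. The first two entries of (4) give $|\kappa s|\le|s|^{1/2}\rho$, with equality only if $|\kappa-1|<1$ and $|s|=\rho^2$. Hence $|Q|$ and $|b_3|$ are at most $|s|^{1/2}\rho\le\rho^2$, and every term of $f_0$ has size at most $|s|\rho^6$.

Up to terms of $f_0$ multiplied by elements of the ideal $(P,Q,b_3)$, we have
$$f-f_0=b_3Q\,(3P^2+3PQ+Q^2+\text{higher order})-2b_3\kappa sZ.$$
This has size less than $|s|\rho^6$ except in the stated case. The claims on initial forms follow.

On the ridge some term other than $Z^2$ and $sP^3$ is active; note that $|s|=\rho^2$ implies $|1-2\kappa|=1$. In the variables $sP,sZ$ the equation $s^2\bar f=0$ is a Weierstrass equation over the $s$-line. Let $g_2,g_3$ be the coefficients of its short form.

If $b_3$ is active, then $g_2(0)=-b_3^4/48$. If $(1-2\kappa)s$ is active, then $g_2$ has a term $-s^4/48$. Otherwise the equation is already in short form. So $(g_2,g_3)\ne(0,0)$, the non-slc points are isolated, and Lemma 2.3 excludes them. ∎

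We record two computations. Since $\Omega=\pm y_2^3u^{-3}\,dy_2\,du\,dP\,dZ$, on the ridge and at its ends we have
$$(|y_3|,|y_0|,|y_2|,|y_1|)=\rho^{-1}\left(|u|^{-\frac32},|u|^{-\frac12},|u|^{\frac12},|u|^{\frac32}\right),\quad |p|=|u|,\quad |q|=\frac{|Q|}{|u|\rho^2}.\tag{5}$$
If only the first four terms of (3) occur, then $f$ is quadratic in $Q$, and its discriminant is $s^2$ times
$$P^2+h_1P+h_0-4P^3(1+P)/s,\qquad h_1=4(\kappa-a_1),\quad h_0=4(\kappa^2-a_1).\tag{6}$$

### 3.3. The components of the limit

**Proposition 3.3.** *Every point of $\Gamma$ is monomial, lies in a tent, or lies on a ridge.*

We need one more lemma.

**Lemma 3.4.** *An invariant quintic $g$ over $k$ that avoids the fixed points is slc. If a non-zero invariant quintic $g$ is not slc on the torus, then up to rotation one of the following holds:*

- *(a) $g=y_0\bar q^{\,2}$, with $\bar q\in\langle y_0^2,y_2y_3\rangle$ irreducible;*
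- *(b) $g$ involves exactly $y_0,y_2,y_3$, contains $A_2$ and $A_3$, and is reduced on the torus.*

*Proof.* **Step 1: free actions.** We adapt Kollár's argument for theta divisors [Kol95]. Let $\Xi\subset\mathbb P^3$ be defined by the multiplier ideal of $(1-\epsilon)\operatorname{div}g$. Nadel vanishing gives $\chi(\mathcal O_\Xi(1))=h^0(\mathcal O_\Xi(1))\le4$. If $G$ acts freely on $\Xi$, this number is divisible by $5$. So it is zero, and $\Xi$ is empty.

**Step 2: multiple factors.** The product of the multiple factors of $g$ other than the variables is semi-invariant, so it is a quadric. Comparing weights gives (a). Assume from now on that $g$ is reduced on the torus.

**Step 3: Newton polytopes of dimension at most $2$.** Use the lattice of invariant characters. A polygon without interior lattice points has width at most one or is twice a unimodular triangle. A reduced curve with such a Newton polygon is nodal. So one of the twelve monomials is interior to the polygon. As this monomial omits a variable, so does $g$, and we get (b).

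**Step 4: the general case.** Suppose the Newton polytope has dimension $3$. By Lemma 2.3, $g$ is non-slc along a curve in the torus. Each branch of this curve at infinity is a $K$-point, and the valuations of its coordinates form a weight vector $v$. The $v$-initial form of $g$ is not slc on the torus, so it is of type (a) or (b).

In case (a), the $K$-point specialises to a non-slc point of (2), so the corresponding tent point is cuspidal. Up to adding a multiple of the degree, the weights of $\alpha,\beta,y,z$ are then a positive multiple of $(1,-3,6,6)$. The tent terms $A_0,C_1,A_3,B_3$ have smaller weight than $C_0$, so they do not occur in $g$. Thus $g$ consists of the first four terms of (3). But (6) has no factor of multiplicity $3$, a contradiction.

So every $v$ is of type (b), and is a positive multiple of a coordinate vector. By the balancing condition all four coordinate vectors occur. Then $g$ contains every $A_i$, which contradicts Step 1. ∎

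*Proof of Proposition 3.3.* Let $w\in\Gamma$, and let $v$ be the monomial valuation with $v(y_i)=w(y_i)$. If the initial form at $v$ is slc on the torus, then $w=v$ by Lemma 2.1.

In case (b), lower $v(y_1)$ until a term involving $y_1$ becomes active. The new initial form is slc on the torus and has only isolated non-slc points on $\{y_0y_2y_3\ne0\}$. By Lemma 2.3 it has none. Lemma 2.1 then identifies $w$ with the new valuation, which is absurd.

In case (a), let $v_r$ be the tent point over $v$ and put $r'=w(q)-v(q)$. If $r'<r$, then $w=v_{r'}$ by Lemma 2.1, which contradicts Lemma 2.2. So $w$ has a centre in the chart $\{\alpha\beta y\ne0\}$ of $v_r$. By Lemma 3.1, $w=v_r$ unless $v_r$ is cuspidal and the centre lies in $\{x=z=0\}$.

In that case put $\rho=\max\{\rho_0,|P|^{1/2},|Z^2/s|^{1/6}\}<1$. Lemmas 2.1 and 3.2 give $w=w_{s,\rho}$. Finally $\rho=\rho_0$, because $\bar F$ is not a binomial. ∎

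## 4. The shape of the dual graph

### 4.1. Walls

Away from the ridges, $\Gamma$ is a union of segments along which $N$ is a polygon. The *direction* $\ell$ of an oriented segment is a weight vector on $y_0,\dots,y_3$, or on $\alpha,\beta,y,z$ in a tent. The active terms have weight $\Sigma(\ell)$, the sum of the four weights.

Call a term $m$ *negative* if $\ell(m)<\Sigma(\ell)$ and *positive* if $\ell(m)>\Sigma(\ell)$. Negative terms are inactive at the start of the segment, and only negative terms can become active along it.

Let $\Phi$ be the simplex of non-negative exponent vectors of degree one in $S$. We regard $\ell$ as a linear function on $\Phi$, and call it a *wall*.

**Lemma 4.1.** *Up to sign and rotation, the monomial segments have directions $T_1,\dots,T_5$ of Table 2. Up to sign, the segments in the tent have directions $V_1,\dots,V_6$ or $T_1,T_3,T_5$.*

In a tent the last three read $(-1,3,4,4)$, $(2,-1,2,2)$ and $(1,-1,0,0)$. The number $r$ is constant along them and increases along each $V_j$.

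**Table 2.** Along the segment, $C_0$ and at least one term from each of the two groups are active. Terms other than $C_0$ that are not listed are positive.

| wall | weights | first group | second group | negative terms |
|---|---|---|---|---|
| $T_1$ | $(1,2,-1,3)$ | $C_3$ | $A_0,B_0,C_2$ | $A_2,B_2$ |
| $T_2$ | $(3,1,-3,4)$ | $C_2$ | $A_1$ | $A_2,B_2,C_3$ |
| $T_3$ | $(1,2,4,-2)$ | $B_1$ | $A_0,B_0$ | $C_1,A_3,B_3$ |
| $T_4$ | $(2,-1,-2,1)$ | $C_2$ | $B_1,B_3$ | $A_1,A_2,B_2,C_3$ |
| $T_5$ | $(0,0,1,-1)$ | $A_1$ | $A_0,B_0$ | $B_1,C_1,A_3,B_3$ |
| $V_1$ | $(1,-3,6,6)$ | $B_1$ | $A_2,B_2,C_2$ | $A_0,C_1,A_3,B_3$ |
| $V_2$ | $(-3,-1,2,2)$ | $C_3$ | $B_1,B_3$ | $A_0,C_1,A_2,B_2,C_2,A_3$ |
| $V_3$ | $(-2,1,3,3)$ | $C_3$ | $C_1$ | $A_0,A_2,B_2,C_2$ |
| $V_4$ | $(-7,1,8,8)$ | $C_3$ | $A_3$ | $A_0,C_1,A_2,B_2,C_2$ |
| $V_5$ | $(-7,1,-2,-2)$ | $C_1$ | $A_1,B_1$ | $A_0,A_2,B_2,C_2,C_3$ |
| $V_6$ | $(3,-9,-2,-2)$ | $C_2$ | $A_1$ | $A_0,B_1,C_1,A_3,B_3$ |

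*Proof.* By Lemma 2.2, $N\cap\Phi$ has dimension $2$. Some elements of $\mathcal R$ give the local coordinates $x,x'$ at the double divisor, so $\ell$ takes both signs on $\Phi$. Hence a triangle of active terms meets the interior of $\Phi$. Here a term is placed at its exponent minus $(1,1,1,1)$.

In the monomial case each variable must have exponent at least $2$ in some vertex of the triangle. Up to rotation this leaves:

- $C_0,C_2,m$;
- $C_0,C_3,m$ with $m\in\{A_0,B_0\}$;
- $C_0,m,m'$ with $m\in\{A_0,B_0\}$ and $m'\in\{A_1,B_1\}$.

In the first case the exponents of $y_1$ and $y_3$ in $m$ must add up to more than $2$, so $m$ has odd index. This gives $T_1,\dots,T_5$.

In a tent $C_0$ is always active. Projection from it maps $\Phi$ to the triangle with vertices $(0,0),(4,0),(0,4)$, and maps the other terms as follows.

| $A_0$ | $A_1$ | $B_1$ | $C_1$ | $A_2$ | $B_2$ | $C_2$ | $A_3$ | $B_3$ | $C_3$ |
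|---|---|---|---|---|---|---|---|---|---|
| $(4,4)$ | $(-1,-1)$ | $(0,2)$ | $(1,5)$ | $(9,-1)$ | $(6,0)$ | $(3,1)$ | $(-1,9)$ | $(-2,6)$ | $(2,-2)$ |

A segment meeting the open triangle has an end among $A_1,B_1,C_3$. This gives the nine stated lines. ∎

These lists also show that no edge of any $N$ meets the interior of $\Phi$. In what follows, paths do not backtrack.

**Lemma 4.2.** *Let $\ell$ precede $\ell'$ on a path in $\Gamma$ that is monomial or runs inside one tent. Then $\{\ell'<0\}\subset\{\ell<0\}$ on $\Phi$, and no term is positive for $\ell$ and negative for $\ell'$.*

*Proof.* For consecutive segments, $-\ell$ and $\ell'$ are inner normals of two facets of one polytope $N$. Each facet contains a full plane section of the interior of $\Phi$, and the two sections are disjoint. The first claim follows.

It remains to see that two walls with a common negative term $m$ are both negative at some point of $\Phi$. A negative term always has weight at most $0$. If one of the two weights is non-zero, a point near $m^{1/5}$ will do.

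Up to rotation, weight $0$ occurs only for
$$(T_1,B_2),\ (T_2,C_3),\ (T_3,B_3),\ (T_3,C_1),\ (V_1,B_3),\ (V_3,C_2),\ (V_4,C_1),\ (-V_5,B_3),\ (-V_6,C_3).$$
Two of these walls sharing $B_j$ both give $y_j$ negative weight. Two distinct ones sharing $C_j$ both give $y_{j+2}y_{j+3}$ negative weight. ∎

### 4.2. Entering a tent

**Lemma 4.3.** *Suppose $\Gamma$ enters the tent from a monomial point $w_0$ in direction $V_j$. Then one of the following holds.*

*(a) Up to rotation the only directions at $w_0$ are $V_3$ and $\sigma V_3$, and the initial form at $w_0$ has no moduli.*

*(b) All other paths from $w_0$ remain monomial, with directions as in the table below. In particular, the terms negative for $V_j$ stay inactive on them.*

| $j$ | $1$ | $2,4$ | $3$ | $5$ | $6$ |
|---|---|---|---|---|---|
| directions | those with $\ell(y_0),\ell(y_3)>0$ | $\sigma^3T_1$ | $\sigma T_1,\sigma^3T_1$ | $\sigma T_1$ | $T_1,T_2$ |

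*If $\Gamma$ enters a ridge from a monomial point, there is no other direction at that point.*

*Proof.* In this proof $a_i,b_i,c_i$ are the coefficients of the monomials $A_i,B_i,C_i$ in $\bar F$ at $w_0$. Scale so that $(a_0,b_0,c_0)=(1,-2,1)$. The tent terms $C_1,C_2$ have coefficients $c_1+b_3$ and $c_2+c_3$. The start of a ridge satisfies the conditions for $V_1$ and has $a_2\ne0$, so we treat it as $j=1$. The direction $V_1$ itself is then excluded, because a cuspidal form is a binomial in $\alpha,\beta,x,z$.

**Step 1: other directions into tents.** The conditions of Table 2 for different $V_j$ are mutually exclusive.

If the tent rotated by $\sigma^2$ is entered, then $a_0a_2\ne0$, so both directions are of type $V_1$ or $V_6$. The first forces $a_3=b_3=0$, while the second needs one of these to be non-zero.

Suppose the tent rotated by $\sigma$ is entered, with quadric $y_0y_3-\lambda y_1^2$. Then $c_1\ne0$, so $j\ne1,6$ and $a_2=b_2=0$. Since $a_0\neq0$, the second direction is $\sigma V_3$ or $\sigma V_4$. Therefore $a_3=b_3=0$ and $c_3=-\lambda$. This forces $j=3$ and $c_2=\lambda$. Now $\sigma V_4$ is excluded, as it requires $c_2+\lambda b_0=0$. The remaining parameters $c_1,\lambda$ can be scaled to $1$. The case of $\sigma^3$ is symmetric.

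**Step 2: monomial directions at $w_0$.** None of $A_0,B_0,C_0$ can be negative. The directions $\pm T_3,\pm T_5$ are excluded, because their initial forms are binomials once $q$ is taken as a coordinate.

By Table 2, one of $a_1,b_1,c_2c_3$ is non-zero, and so is one of $a_1,b_1,c_1,a_3,b_3$. Among the rotations of the $\pm T_i$, this leaves
$$T_1,\quad \sigma T_1,\quad \sigma^3T_1,\quad T_2,\quad T_4 .$$
For $j=2,3,4$ we have $c_2=-c_3\ne0$. This excludes $T_2$ and $T_4$, and also $T_1$, whose initial form is again a binomial. Moreover $\sigma T_1$ needs $b_3=0\ne c_1$. Comparing with Table 2 gives the stated lists. For $j=1$ only $T_1,T_2,T_4$ remain, and all three need $a_2=0$. This settles the case of a ridge. In the situation of Step 1 the lists for the two tents are disjoint, which gives (a).

**Step 3: continuing the paths.** By Lemma 4.2 the negative regions shrink. No wall has a smaller negative region than $T_1$, and only $T_1$ has a smaller one than $T_2$. So the lists persist.

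Suppose such a path reaches a second entrance to a tent or ridge. By Step 2, its first direction and its reversed last direction each give negative weight to at most two variables. By nesting, the path is then a single segment of direction $T_4$, and the two entrances are of type $V_1$ or $V_6$, rotated against each other by $\sigma^2$. One makes $B_3$ inactive on the segment and the other makes $B_1$ inactive. This contradicts Table 2. ∎

**Remark 4.4.** Suppose a path leaves the tent in direction $-V_5$. At the exit point and beyond, the only possibly active tent terms are $C_0,A_1,B_1,C_1,A_3,B_3$. They are monomials in the coordinates $y_0,y_1,y_3,q$, and only those negative for $-V_5$ can become active. The same holds for $-V_6$, with the terms $C_0,A_1,A_2,B_2,C_2,C_3$ and the coordinates $y_0,y_1,y_2,q$.

By Lemma 2.2 we may therefore count the moduli of these points as if they were in the tent. We call the union the *extended tent*.

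### 4.3. The ends of a ridge

Let $\gamma\in\{1,\frac32,3\}$ be the first slope of the ridge. Let its last slope be the $j$-th of $-1,-\frac32,-2,-3$.

**Lemma 4.5.** *Suppose $\Gamma$ meets the ridge.*

1. *If $\gamma>1$, then $\Gamma$ does not continue beyond the front end, where the initial form depends only on $\kappa$. If $\gamma=3$, this end is monomial and has no moduli. If $\gamma=1$, the initial forms at the front end and beyond depend only on $\kappa$ and $a_1$.*
2. *If $j\le3$, the back end and the points beyond it contribute at most $3-j$ moduli. If $j\ge3$ there are no points beyond it. If $j=4$ the back end is not in $\Gamma$.*

*Proof.* (1) If $|s|=1$ at the front end, then this end is monomial and Lemma 4.3 applies. Otherwise it lies in the tent, and its initial form consists of $\alpha\beta z^2+\alpha x^3$ and multiples of $A_1$ and $C_3$.

The only further direction allowed is $-V_2$. It needs $A_1$ inactive, so $\gamma=1$. It leads to a point where only $C_0,B_1,C_3,A_1$ can be active, and $\Gamma$ stops there by Table 2 and Lemma 4.3. Finally, $\hat a_1$ is inactive at the front end if $\gamma>1$, and $\kappa$ reduces to $0$ or $1$ if $\gamma=3$.

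(2) At the back end the initial form is
$$\alpha\beta z^2+\alpha x^3+a_0\alpha^5\beta^5+c_1\alpha^2\beta^5x+a_3\beta^{10}+b_3\beta^3xz,$$
with the inactive terms omitted. These include the first $j-1$ of the last four. So this form has at most $3-j$ moduli if $j\le3$. If $j=4$ it is a trinomial, and the back end is not a component.

The only further directions allowed are $T_3$ and $-V_5$. Both need $a_3$ and $b_3$ inactive, so the back end then has no moduli. The direction $T_3$ needs $j=1$, and beyond it only $C_0,A_0,B_1,C_1,A_3,B_3$ can be active. The direction $-V_5$ needs $j\le2$, and the same list without $A_0$ applies. These lists give at most $2$ and $1$ moduli. ∎

## 5. Irreducible limits

**Proposition 5.1.** *The surface $X_0$ is irreducible only if $Y_0$ is an invariant quintic or a surface (2) in $\mathbb P(1,1,2,4)$. Every slc surface of these two kinds is a limit.*

*Proof.* We use the following observation. Let $g\in\mathcal R$, and let $w'$ be the normalised valuation of a chart with $w'(g)=0$. If $\bar g$ is not identically zero on $\{\bar F=0\}$, then $g$ is not identically zero on $Y_0$. This holds because the chart maps to $\operatorname{Spec}\mathcal R$.

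All points of $\Gamma$ are $G$-invariant. So if $X_0$ is irreducible, $Y_0$ lies in a single component $w$. Each $\bar y_i$ is a unit on the torus of every chart used in Proposition 3.3. By the observation, every $|y_i|$ attains its maximum over the normalised valuations at $w$.

Every wall gives some $y_i$ negative weight, so no wall starts at $w$. By (5), $w$ is not an end of a ridge.

Suppose $w$ lies on a ridge. By (5), the maximality of $|y_1|$ and $|y_3|$ forces $\gamma=3$ and $j\ge3$. By Lemma 4.5, $\Gamma$ then lies in the closed ridge. So $|p|$ is maximal only at the front end, where $p$ does not divide $\bar F$. This contradicts the observation.

Hence $\Gamma$ is a single monomial point or tent point, and $\mathcal P_0$ is $\mathbb P^3$ or $\mathbb P(1,1,2,4)$. For the converse, lift the equation. ∎

At a fixed point of such a $Y_0$, the group acts non-trivially on the generator $y_i$ of $\omega_{Y_0}$, or on the generator $z$ of $\omega_{Y_0}^{[2]}$. So the index of $X_0$ there is divisible by $5$.

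**Lemma 5.2.** *Suppose $X_0$ has only quotient singularities. Then its non-Gorenstein points are of type $\frac1{25d}(1,10d-1)$, except for one point $\frac1{100}(1,29)$ when $Y_0$ is a surface (2).*

*Proof.* At a fixed point in the smooth locus of the ambient space, $Y_0$ has a Du Val singularity. For a suitable generator of $G$ the tangent weights are $(1,-1,2)$. So the invariant local equation is $x_1x_2=x_3^{5d}$.

The surface (2) contains the term $y^5$, since otherwise it would be singular along $\{\alpha=\beta=0\}$. Hence it meets the singular locus of $\mathbb P(1,1,2,4)$ only at $(0:0:0:1)$. There it is the quotient by $\pm1$ of
$$y_2y_3=y_0^2,\qquad y_0+c\,y_1^2y_2+c'y_1y_3^2+y_1^5+\dots=0 .$$
This is equivariantly $y_2y_3=y_1^{10}$. The group $\{\pm1\}\times G$ acts on $(y_2,y_3,y_1)$ as $\frac1{10}(3,7,1)$. The quotient is $\frac1{100}(1,69)\cong\frac1{100}(1,29)$. ∎

The general quintic without the term $A_0$ has $11-4=7$ moduli. So does the general surface (2). In both cases the embedding is recovered from the canonical ring. By Bertini's theorem they are smooth away from one fixed point. This gives the divisors $(W_5)$ and $(W_{10})$.

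By Lemma 3.4, all quintics in which every $A_i$ has coefficient $1$ are slc. They give an affine open set $\mathfrak A\subset\overline{\mathfrak G}$, which is a finite quotient of $\mathbb A^8$.

The boundary has codimension at least $2$ in $\mathfrak A$. Indeed, these quintics are smooth along the coordinate lines, and elsewhere the twelve monomials define an immersion. So the discriminant is irreducible, and if it is a divisor its general member is nodal by biduality.

## 6. Reducible limits

### 6.1. Classification of possible cases

A *twist* is one of the following ways of rescaling coefficients by powers of a parameter $\tau$.

- For $\ell$ among $T_1,\dots,T_5,V_1,\dots,V_4$, multiply each negative term $m$ by $\tau^{\Sigma(\ell)-\ell(m)}$. For the $V_j$ we use the tent terms.
- Multiply each tent term of degree $d$ in $q$ by $\tau^{2-d}$.
- Fix $\gamma\in\{1,\frac32,3\}$ and use the coordinates $e,\hat a_1,a_2,\hat b_2,a_0,c_1,a_3,b_3$. Write each entry of (4) as $|cs^i|$, and multiply $c$ by $\tau^{\gamma-i}$ if $i<\gamma$. For $\gamma=1$ we use $a_1$ as a coordinate in place of $\hat a_1$.

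Apply a twist with $\tau=t$ to algebraically independent constants. The first two kinds give the families $(T_j)$, $(V_j)$ and $(W_{10})$. The values $\gamma=1$ and $\frac32$ give $(IV)$ and $(III)$. The value $\gamma=3$ gives $(I_2)$ or $(I_1)$, according as $\kappa$ tends to $0$ or to $1$.

**Proposition 6.1.** *Every boundary divisor comes from one of the fourteen families of Table 1.*

*Proof.* Choose $F$ generic, inducing the valuation of the divisor, so that $Y_0$ has $7$ moduli.

The functions of the coefficients that are invariant under a twist and under rescaling the variables form a field of transcendence degree $7$. Suppose all the initial forms are defined over the algebraic closure of its residue field. By Lemma 2.2 this residue field also has transcendence degree $7$, so the valuation is trivial on the field. Then $F$ is a twist of a generic constant quintic. In each case below, the presence of the wall, tent or ridge gives $|\tau|<1$. So it suffices to find a twist that preserves all the initial forms up to rescaling.

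**Case 1: $\Gamma$ is monomial.** If $\Gamma$ is a point, the divisor is $(W_5)$ by Section 5. Otherwise take a segment, with direction $T_j$. By Lemma 4.2, the negative terms are inactive on one side and the positive terms on the other. So the twist along $T_j$ preserves all the initial forms.

The case $T_5$ does not occur. Each of its two initial forms has eight terms. After completing the square they have seven terms, in the coordinates $y_0,y_1,y_2,q$ and $y_0,y_1,y_3,q$ respectively. This leaves at most $3+3$ moduli.

**Case 2: $\Gamma$ meets a tent but no ridge.** If $\Gamma$ lies in the extended tent, use the twist for $(W_{10})$, which only rescales $q$.

Otherwise $\Gamma$ enters the tent in a direction $V_j$ with $j\le4$. These four walls all give $z$ positive weight. By Lemma 4.2, the paths starting in this direction therefore stay in the extended tent, and the positive terms are inactive on them.

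In case (b) of Lemma 4.3, the twist along $V_j$ preserves all the initial forms. In case (a), each of the two tents involves seven terms, so there are at most $3+3$ moduli.

**Case 3: $\Gamma$ meets a ridge.** Use the twist for its first slope $\gamma$. Entries of larger slope are inactive on the ridge. If $\gamma=1$, then $\hat a_1$ has the same leading term as $a_1-\kappa^2$. By Lemmas 3.2 and 4.5, the twist preserves the initial forms on the ridge, at its front end and beyond that end.

These forms involve only the first $4+j$ of the eight coordinates, so they have at most $3+j$ moduli. If $j\le3$, Lemma 4.5 bounds the total by $6$. Hence $j=4$, and there are no other components. ∎

### 6.2. Cases $(IV)$, $(III)$, $(I_2)$, $(I_1)$

**Proposition 6.2.** *These four families define boundary divisors with reducible general member.*

*Proof.* Exceptional divisors over a threefold with canonical singularities are ruled [Rei80]. So a non-ruled surface $\{\bar F=0\}$ in any chart is birational to a component of $Y_0$.

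In each family the ridge has a single corner $w$. The initial form there is the pull-back under $s=u^5$ of the Weierstrass equation in Lemma 3.2. This equation defines a rational elliptic surface. Its fibre at $s=0$ has type $I_1$, and its fibre at $s=\infty$ has type $IV$, $III$, $I_2$ or $I_1$ respectively.

The pull-back has Euler number at least $5\cdot7$, so it is properly elliptic. It determines $(g_2,g_3)$ up to two scalings and finitely many choices. From $g_2(0)$ we recover $b_3$ up to a root of unity. The rest of $g_2$ then gives the coefficient of $P$, and $g_3$ gives the remaining coefficients. So this surface has $5$, $6$, $7$ or $7$ moduli respectively.

For $(IV)$ and $(III)$ we also use the front end, where the surface is the double cover branched along (6). With $x=-4/u^5$, the classical invariants of this quartic in $P$ are
$$I=1+(12h_0-3h_1)x,\qquad J=-2+(72h_0+9h_1-27h_1^2)x-27h_0x^2 .$$
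So this is an elliptic K3 surface. Its elliptic pencils are defined over every algebraically closed field of definition. The pencil determines, up to finitely many choices, the ratios
$$\frac{72h_0+9h_1-27h_1^2}{12h_0-3h_1},\qquad \frac{h_0}{(12h_0-3h_1)^2}.$$
These are algebraically independent in case $(IV)$. In case $(III)$ we have $h_0=0$, and the first ratio is non-constant. The moduli at $w$ are independent of these, so the totals are $5+2$ and $6+1$.

Thus each family defines a divisor, and it lies in the boundary because $Y_0$ has a properly elliptic component. The other ten families have no ridge, so we are in Case 3 above. By Lemma 4.5 and (5), $\Gamma$ is the segment from the front end to $w$. The observation in Proposition 5.1, applied to $p$ and $y_3$, shows that both components of $\mathcal P_0$ contain a component of $Y_0$. ∎

For later use we note two consequences of (5). In cases $(I_2)$ and $(I_1)$, all canonical sections vanish on the front component. In cases $(IV)$ and $(III)$, the sections $y_1,y_1^2,p,q$ are supported on the front component, while $y_0,y_2,y_3$ vanish on it.

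### 6.3. Cases $(T_j)$ and $(V_j)$

**Proposition 6.3.** *For $1\le j\le4$, the families $(T_j)$ and $(V_j)$ define boundary divisors whose general member has two components.*

*Proof.* Let $\ell$ be the wall, let $w_1$ be the Gauss valuation and let $w_2=w_1+\ell$.

**Step 1: $\Gamma=[w_1,w_2]$.** For $(T_j)$ there are no tents, and $w_1,w_2$ are the only possible components. Neither is all of $\Gamma$, since $\ell$ takes both signs on the $y_i$.

For $(V_j)$ there is one tent and no ridge. If $\Gamma$ meets the tent, it contains $w_1$ or $w_2$. If $\Gamma$ were monomial, it would still contain $w_1$. Indeed, $A_0,C_0,B_1,A_1$ are active at $w_1$, so some monomial has its normalised exponent in the interior of $N$. Among monomial valuations, its absolute value is maximal only at $w_1$.

By Step 2 of Lemma 4.3, the only direction at $w_1$ is $\ell$. Any direction at $w_2$ other than $-\ell$ must leave the tent, so it is $-V_5$ or $-V_6$. The active terms exclude both. The claim follows.

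The components of $\mathcal P_0$ are therefore the $\operatorname{Proj}$ of the parts $\ell\ge0$ and $\ell\le0$ of the two graded rings. By Bertini's theorem each contains one component of $Y_0$. When only one variable has negative weight, the second is the weighted projective space in Table 1.

**Step 2: the index of $X_0$ is prime to $5$.** Away from the double locus, $Y_0$ is locally $\{\bar F=0\}$ in $\mathbb P^3$ or $\mathbb P(1,1,2,4)$. By Table 2 it has no fixed point there.

Modulo $5$, each $\ell$ is a non-zero multiple of the weights of $G$. So the minimal monomials in two variables with $\ell=0$ are $G$-invariant. Their degrees are prime to $5$, because $G$ fixes no coordinate line pointwise. They have no common zero on the double locus, which proves the claim.

**Step 3: the limit lies on no other divisor.** The complement of the affine open set $\mathfrak A$ has pure codimension one. So $X_0$ lies on a boundary divisor, which by Proposition 6.1 comes from one of the fourteen families. By Step 2 this divisor is neither $(W_5)$ nor $(W_{10})$.

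The two parts of its general member therefore specialise to the two components of $Y_0$. A section vanishing on one part specialises to a section with the same character that vanishes on the corresponding component.

In degrees $1$ and $2$, these sections are read off from the signs of $\ell$. No non-invariant monomial has $\ell=0$. So if one of our eight limits lies on the divisor of another, their non-invariant sections are distributed in the same way. The distributions are as follows.

- For $T_1,T_2,T_3,V_2$, one component supports a single $y_i$. The bicanonical sections supported on it are spanned by $y_i^2$ and, respectively, by nothing else, $y_iy_{i-1}$, $y_iy_{i+1}$, or $q$. The section $q$ has the character of $y_{i-1}^2$.
- For $T_4$ and $V_1$, the canonical sections split as $\{y_1,y_2\},\{y_0,y_3\}$. The non-invariant bicanonical sections split as $4+4$ and $5+3$ respectively.
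- For $V_4$ and $V_3$, the canonical sections split as $\{y_1,y_3\},\{y_0,y_2\}$. The non-invariant bicanonical sections split as $4+4$ and $5+3$ respectively.

These eight distributions are distinct. None is compatible with the properties noted after Proposition 6.2. So the divisor containing $X_0$ comes from its own family. ∎

## 7. Conclusions

We now assemble the results and justify Table 1.

**Theorem 7.1.** *Let $Y=\{F=0\}$ be any family of smooth invariant quintics. Consider the finite set consisting of the normalised monomial points and tent points with three-dimensional Newton polytope, and the corners of the ridges. Let $\mathcal R\subset S$ be the ring on which these valuations are non-negative. Then the stable model of $Y/G$ is the quotient by $G$ of the closure of $Y$ in $\operatorname{Proj}\mathcal R$.*

*Proof.* By Proposition 3.3 and Lemma 2.2, this set contains all components of $\mathcal P_0$. Now apply (1). ∎

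**Theorem 7.2.** *The variety $\overline{\mathfrak G}$ has exactly fourteen boundary divisors, those of Table 1. On two of them the general surface has a single Wahl singularity. On the other twelve it is reducible.*

*Proof.* There are no others by Proposition 6.1. All fourteen occur by Section 5 and Propositions 6.2 and 6.3. They are distinct, because a divisor determines $\Gamma$ and its initial forms up to rotation and rescaling. ∎

**Corollary 7.3.** *Let $X_0$ be a stable limit of $\mathbb Z/5$-Godeaux surfaces.*

1. *If $X_0$ is irreducible, it is the quotient by $G$ of a quintic or of a surface of degree $10$ in $\mathbb P(1,1,2,4)$.*
2. *If $X_0$ has only quotient singularities, its index is $1$, $5$ or $10$. The Wahl singularities occurring on such limits are exactly $\frac1{25}(1,9)$ and $\frac1{100}(1,29)$.*
3. *The Gorenstein locus of $\overline{\mathfrak G}$ is $\mathfrak A$, a finite quotient of $\mathbb A^8$.*

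*Proof.* The first two statements follow from Proposition 5.1 and Lemma 5.2. A Gorenstein stable surface with $K^2=1$ is irreducible. By Section 5 its cover then has no fixed point, so it is a quintic containing every $A_i$. ∎

**Remark 7.4.** By (3), the fundamental group of a Gorenstein limit surjects onto $\mathbb Z/5$. This disagrees with the first arXiv version of [FPR], where the surfaces of type $(E_5)$ with reducible polarisation are stated to be simply connected. In the van Kampen computation there, the second component of the conductor identifies each loop with its image under the degree two endomorphism $\psi$. The resulting group is $\operatorname{coker}(1-\psi_*)$, which has order $5$.
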